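\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\Sp{\mathbb{S}}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cR{\mathcal{R}}
\newcommand\cY{\mathcal{Y}}
\newcommand\gcan{g_{\mathrm{can}}}
\newcommand\ga{\gamma}
\newcommand\de{\delta}
\newcommand\ep{\varepsilon}
\newcommand\la{\lambda}
\newcommand\om{\omega}
\newcommand\lan{\langle}
\newcommand\ran{\rangle}
\DeclareMathOperator\Real{Re}
\DeclareMathOperator\Imag{Im}

\begin{document}

\title[Optimal magnetic fields for zero modes]{Optimal magnetic fields for Dirac zero modes\\ in odd dimensions}
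\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how small a magnetic field on $\RR^n$ can be, in the conformally invariant $L^{\frac n2}$-norm, if its Dirac operator has a zero mode. For every odd $n\geq5$ we find the sharp lower bound and show that it is attained exactly by the conformal images of the Hopf field of~$\Sp^n$, that is, by the examples of Dunne and Min. Together with the recent three-dimensional theorem of Wang and Zhang, this answers a question of Frank and Loss in all odd dimensions. The proof connects zero modes with a scalar Sobolev inequality for functions on the sphere whose center of mass is at the origin, which we establish with an explicit constant.
\end{abstract}

\maketitle

\section{Introduction}\label{S.intro}

Zero modes of magnetic Dirac operators have been studied in mathematical physics since Fr\"ohlich, Lieb and Loss~\cite{FLL} showed that they govern the collapse of one-electron atoms in a magnetic field. To fix the notation, let $n=2\nu+1\geq3$ and let $\ga_1,\dots,\ga_n$ be Hermitian $2^\nu\times2^\nu$ matrices with $\ga_i\ga_j+\ga_j\ga_i=2\de_{ij}$. The Dirac operator associated with a real $1$-form~$A$ is
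\[
D_A:=-i\ga_j(\nabla_j-iA_j)\,,
\]
where repeated indices are summed. Given $A\in L^n(\RR^n)$, a \emph{zero mode} is a nontrivial distributional solution of $D_A\psi=0$ that belongs to $L^r(\RR^n,\CC^{2^\nu})$ for some $r\in(\frac n{n-1},\infty)$, for instance $r=2$.

The \emph{magnetic field} is the $2$-form $F:=dA$. At each point there is an orthonormal coframe in which $F=\sum_{j=1}^\nu f_j\,e^{2j-1}\wedge e^{2j}$, and we shall use the pointwise norms
\begin{equation}\label{E.norms}
|F|:=\Big(\sum_{j}f_j^2\Big)^{\frac12}=\Big(\sum_{i<j}F_{ij}^2\Big)^{\frac12}\,,\qquad |F|_*:=\sum_j|f_j|\leq\sqrt\nu\,|F|\,.
\end{equation}
The second one is the operator norm of the Pauli term $\frac i2F_{ij}\ga_i\ga_j$.

\subsection{The size of a magnetic field that supports a zero mode}

The first zero modes were found by Loss and Yau~\cite{LY} for $n=3$, and Dunne and Min~\cite{DM} extended the construction to all odd~$n$. Their examples are best described on the unit sphere $\Sp^n\subset\RR^{n+1}$. A \emph{Hopf form}~$\eta$ is the $1$-form dual to a Killing field of unit length, that is, to a field $x\mapsto\Sigma x$ with $\Sigma$ skew-symmetric and orthogonal. The potential $\frac n2\eta$ has a zero mode on $(\Sp^n,\gcan)$, and hence so do its conformal pullbacks to~$\RR^n$.

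\begin{definition}\label{D.Hopf}
A \emph{Hopf magnetic field} on $M=\RR^n$ or $M=\Sp^n$ is a $2$-form $F=\frac n2\,\Phi^*d\eta$, where $\eta$ is a Hopf form and $\Phi:M\to\Sp^n$ is a conformal embedding.
\end{definition}

These fields satisfy $\|F\|_{L^{n/2}}=n\sqrt\nu\,|\Sp^n|^{2/n}$. The following theorem, due to Frank and Loss~\cite{FL1,FL2} and to Wang and Zhang~\cite{WZ2}, collects the known lower bounds.

\begin{theorem}[\cite{FL1,FL2,WZ2}]\label{T.known}
Let $n\geq3$ be odd and assume that $A\in L^n(\RR^n)$ has a zero mode. Then:
\begin{enumerate}
\item $\|A\|_{L^n}\geq\frac n2|\Sp^n|^{1/n}$, and this is sharp~\cite{FL2}.
\item $\|F\|_{L^{n/2}}\geq\frac n2\sqrt\nu\,|\Sp^n|^{2/n}$~\cite{FL1}.
\item If $n=3$, then $\|F\|_{L^{3/2}}\geq3|\Sp^3|^{2/3}$, and this is sharp~\cite{WZ2}.
\end{enumerate}
\end{theorem}

The gauge invariant quantity is the norm of~$F$, and for it the bound (ii) misses the value of the Hopf magnetic fields by a factor of~$2$. Frank and Loss raised the question of finding the sharp constant. Item~(iii) answers it for $n=3$. It is an application of the sharp inequality between the helicity and the $L^{3/2}$-norm proved in~\cite{WZ2}. To the best of our knowledge, the question has remained open for every $n>3$.

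It is not obvious what answer to expect. Frank and Loss also proposed the potentials of Loss--Yau and Dunne--Min as optimizers of a Sobolev inequality that bounds $\inf_\phi\|A-d\phi\|_{L^n}$ by $\|dA\|_{L^{n/2}}$. Combined with~(i), this would have given the sharp bound for~$F$, but it has turned out to be false in every odd dimension~\cite{WZ1,BM}.

\subsection{Analysis of the odd-dimensional case via a scalar Sobolev inequality}

Our main result settles the problem in all the remaining odd dimensions:

\begin{theorem}\label{T.main}
Let $n\geq5$ be odd. If $A\in L^n(\RR^n)$ has a zero mode and $F=dA\in L^{n/2}(\RR^n)$, then
\begin{equation}\label{E.main}
\big\||F|_*\big\|_{L^{n/2}}\geq\frac{n(n-1)}2\,|\Sp^n|^{\frac2n}\,,
\end{equation}
and consequently
\begin{equation}\label{E.main2}
\|F\|_{L^{n/2}}\geq n\sqrt{\frac{n-1}2}\;|\Sp^n|^{\frac2n}\,.
\end{equation}
Equality holds in either inequality if and only if $F$ is a Hopf magnetic field, and every such field supports a zero mode.
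\end{theorem}

\begin{remark}
All the numbers $|f_j|$ in~\eqref{E.norms} coincide for a Hopf magnetic field. Therefore \eqref{E.main} gives the sharp constant for any choice of a Schatten norm of the matrix $(F_{ij})$.
\end{remark}

Our argument has points in common with the idea used by Enciso, Gerner and Peralta-Salas~\cite{EGP} to study optimal metrics for the first curl eigenvalue on $3$-manifolds. They observe that both the $L^{3/2}$-norm of an exact field and its helicity are conformally invariant. One is thus free to choose the metric in its conformal class, and H\"older's inequality singles out as optimal the configurations in which an eigenfield has constant length. In our setting the $L^{n/2}$-norm of an exact $2$-form is likewise conformally invariant, as is the requirement that a zero mode exist. The correspondence between minimizing fields and optimal metrics in~\cite{EGP} also has a counterpart here (Corollary~\ref{C.metrics}).

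To prove Theorem~\ref{T.main} we need two new ingredients. The first one is an integral identity on the round sphere. It implies that, if $\psi$ is a zero mode, the function $u:=|\psi|^{\frac{n-1}n}$ satisfies
\begin{equation}\label{E.intro}
\int_{\Sp^n}|F|_*\,u^2\geq\frac{2n}{n-1}\int_{\Sp^n}\Big(|\nabla u|^2+\frac{(n-1)^2}4u^2\Big)\,.
\end{equation}
This is an equality for $A=\frac n2\eta$. To obtain it we combine the Schr\"odinger--Lichnerowicz formula, which underlies Theorem~\ref{T.known}(ii), with a second curvature identity that is quartic in the spinor.

The estimate~\eqref{E.intro} cannot be closed with the usual Sobolev inequality, because $\frac{(n-1)^2}4$ is larger than the conformal constant $\frac{n(n-2)}4$. However, \eqref{E.intro} holds for every round metric in the conformal class, and we can pick one for which $u$ is \emph{balanced}, meaning that $\int_{\Sp^n}x\,|u|^{\frac{2n}{n-2}}=0$. Our second ingredient is that for balanced functions the Sobolev inequality improves by the required amount. Here and in what follows, integrals and norms on~$\Sp^n$ refer to the uniform \emph{probability} measure unless otherwise stated.

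\begin{theorem}\label{T.Sobolev}
Let $n\geq5$. Every balanced function $u\in H^1(\Sp^n)$ satisfies
\[
\|u\|_{L^{\frac{2n}{n-2}}}^2\leq\|u\|_{L^2}^2+\frac4{(n-1)^2}\,\|\nabla u\|_{L^2}^2\,,
\]
with equality if and only if $u$ is constant.
\end{theorem}

Improved inequalities for balanced functions go back to Aubin~\cite{Aubin}. Chang and Yang~\cite{CY} proved by a compactness argument that the inequality above holds with some unspecified coefficient smaller than $\frac4{n(n-2)}$ in front of the gradient. We need the explicit value. To reach it we adapt the second variation argument of Frank and Lieb~\cite{FLieb}, which in turn builds on an idea of Hersch~\cite{Hersch}, correcting their test functions by infinitesimal conformal transformations.

There are no Hopf forms in even dimensions, and we do not address that case.

\subsection{Organization of the paper}

Section~\ref{S.identity} is devoted to zero modes on the sphere and to the identity behind~\eqref{E.intro}. Theorem~\ref{T.Sobolev} is proved in Section~\ref{S.Sobolev}, which does not involve spinors. In Section~\ref{S.main} we put both results together to prove Theorem~\ref{T.main} and its corollary on optimal metrics. The passage from $\RR^n$ to $\Sp^n$ under our weak regularity assumptions is justified in Appendix~\ref{S.app}.

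\section{Zero modes on the round sphere}\label{S.identity}

We say that a real $1$-form $A$ on $\Sp^n$ is \emph{admissible} if $A\in L^n$ and $F=dA\in L^{n/2}$. A zero mode on $\Sp^n$ is a nontrivial solution $\psi\in H^1$ of $D_A\psi=0$. Indices refer to a local orthonormal frame, Hermitian products are antilinear in the first slot, and we write $\ga_{ij}:=\ga_i\ga_j-\de_{ij}$, $\ga(X):=X_j\ga_j$ and $\nabla^A:=\nabla-iA$. The standard facts about spinors that we use can be found in~\cite{Ginoux}.

\subsection{Conformal invariance and the Hopf potential}

Let $\Phi$ be a conformal diffeomorphism of~$\Sp^n$, with $\Phi^*\gcan=|\Phi'|^2\gcan$. Pulling back by~$\Phi$ preserves the $L^{n/2}$-norms of $|F|$ and $|F|_*$. By the conformal covariance of the Dirac operator, a zero mode $\psi$ of $A$ gives rise to a zero mode $\psi_\Phi$ of $\Phi^*A$ with
\begin{equation}\label{E.cov}
|\psi_\Phi|=|\Phi'|^{\frac{n-1}2}\,|\psi|\circ\Phi\,.
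\end{equation}
This includes maps that reverse the orientation, since in odd dimensions the two irreducible Clifford modules only differ in the sign of all the~$\ga_j$.

We shall use the conformal diffeomorphisms
\[
\Psi_v(x):=\frac{(1-|v|^2)(x+v)}{|x+v|^2}+v\,,\qquad |\Psi_v'(x)|=\frac{1-|v|^2}{|x+v|^2}\,,
\]
where $v\in\RR^{n+1}$ and $|v|<1$, together with the following variant of Hersch's lemma.

\begin{lemma}\label{L.Hersch}
Let $\rho\in L^1(\Sp^n)$ be nonnegative and not identically zero, and let $s\geq0$. Then $\int\Psi_v\,|\Psi_v'|^{-s}\rho=0$ for some $v$ with $|v|<1$.
\end{lemma}

\begin{proof}
The integral is a positive multiple of $V(v):=\int\Psi_v(x)\,|x+v|^{2s}\rho(x)$. By dominated convergence $V$ extends continuously to the closed ball, and $V(v)$ is a positive multiple of $v$ when $|v|=1$. Hence $V$ has an interior zero by Brouwer's theorem.
\end{proof}

With a unit spinor $\chi$ we associate a real vector $J$ and a real $2$-form $\om$ through
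\begin{equation}\label{E.Jom}
J_i:=\lan\chi,\ga_i\chi\ran\,,\qquad \lan\chi,\ga_i\ga_j\chi\ran=\de_{ij}+i\om_{ij}\,.
\end{equation}
The matrices $s_j:=-i\ga_{2j-1}\ga_{2j}$, $1\leq j\leq\nu$, are commuting Hermitian involutions, and their common fixed space is a line, spanned by a unit spinor~$\chi_0$. The matrix $\ga_n$ commutes with all of them. Every other $\ga_i$, and every $\ga_{ij}$ that is not a multiple of some $s_l$, anticommutes with one of them. Therefore
\begin{equation}\label{E.pure}
J=\pm e_n\,,\qquad \ga(J)\chi=\chi\,,\qquad \om=\sum_je^{2j-1}\wedge e^{2j}\qquad\text{if }\chi\in\CC\chi_0\,.
\end{equation}

For either choice of sign, the spinor bundle of $\Sp^n$ is trivialized by Killing spinors, $\nabla_i\kappa=\pm\frac i2\ga_i\kappa$, and these have constant length. In particular, the curvature of $\nabla^A$ is
\begin{equation}\label{E.curv}
[\nabla_i^A,\nabla_j^A]=\tfrac12\ga_{ij}-iF_{ij}\,.
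\end{equation}
For completeness we recall the examples of~\cite{LY,DM} in this language.

\begin{proposition}\label{P.Hopf}
If $\eta$ is a Hopf form, $A=\frac n2\eta$ has a smooth zero mode of constant length. Its magnetic field satisfies $|F|_*=n\nu$ and $|F|=n\sqrt\nu$.
\end{proposition}

\begin{proof}
Take the solution of $\nabla_i\chi=\frac i2\ga_i\chi$ that equals $\chi_0$ at a given point. Then $\nabla_iJ_j=\om_{ij}$, so $J=\Sigma x$ with $\Sigma$ skew-symmetric. The values~\eqref{E.pure} of $J$ and $\nabla J$ at that point show that $\Sigma$ is orthogonal. Thus $|J|\equiv1$, and $\lan\chi,\ga(J)\chi\ran=1$ forces $\ga(J)\chi=\chi$. For $A=\frac n2J^\flat$ we get $D_A\chi=\frac n2\chi-\ga(A)\chi=0$ and $F=n\om$. All Hopf forms are related by isometries, so we are done.
\end{proof}

\subsection{An integral identity}

Let $\psi$ be a zero mode. On the set $\{\psi\neq0\}$ we write $\psi=e^f\chi$ with $|\chi|=1$, define $J$ and $\om$ by~\eqref{E.Jom}, and decompose
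\begin{equation}\label{E.Xi}
\Xi_i:=e^{-f}\nabla_i^A\psi=(b_i-ia_i)\chi+\Theta_i\,,\qquad\lan\chi,\Theta_i\ran=0\,.
\end{equation}
Here $a$ and $b=\nabla f$ are real. We set $\om(a,b):=\om_{ij}a_ib_j$, $|\Theta|^2:=\sum_i|\Theta_i|^2$ and
\[
P:=\tfrac12F_{ij}\om_{ij}\,,\qquad Q:=\om_{ij}\Imag\lan\Theta_i,\Theta_j\ran\,.
\]
Since $P=-\lan\chi,\frac i2F_{ij}\ga_i\ga_j\chi\ran$, we have $|P|\leq|F|_*$. Integrals involving these quantities are taken over $\{\psi\neq0\}$. The zero mode equation reads
\begin{equation}\label{E.Dirac}
\ga_i\Theta_i=(ia_j-b_j)\ga_j\chi\,,
\end{equation}
and by~\eqref{E.Jom} it implies
\begin{equation}\label{E.Dirac2}
|\ga_i\Theta_i|^2=|a|^2+|b|^2-2\om(a,b)\,.
\end{equation}
Finally, we introduce the energy
\[
\cE(u):=\int\Big(|\nabla u|^2+\frac{(n-1)^2}4u^2\Big)\,.
\]
The following is the main result of this section. Its proof relies on two lemmas that are postponed to Section~\ref{SS.tech}.

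\begin{theorem}\label{T.identity}
Let $n\geq3$ be odd and let $\psi$ be a zero mode of an admissible potential. Then $u:=|\psi|^{\frac{n-1}n}$ is in $H^1(\Sp^n)$ and
\[
\int Pu^2=\frac{2n}{n-1}\,\cE(u)+\int\cR\,u^2\,,
\]
where
\[
\cR:=\frac{n\,(\nu-|\om|^2)}{2(n-1)}+\frac{|\Theta|^2-Q}{n-1}+\Big(2|\Theta|^2-Q-\frac{|\ga_i\Theta_i|^2}{n-1}\Big)
\]
is a sum of three nonnegative terms.
\end{theorem}

\begin{proof}
We multiply the identity~\eqref{E.I} of Lemma~\ref{L.identities} by $\frac{2n-1}{n-1}$ and subtract $\frac n{n-1}$ times the identity~\eqref{E.II}. This expresses $\int Pu^2$ as the integral of $u^2$ times
\begin{multline*}
\frac{n(2n-1)}4-\frac{n\,|\om|^2}{2(n-1)}+\frac{(2n-1)|\Theta|^2-nQ}{n-1}\\
-\frac{|a|^2-2\om(a,b)}{n-1}+\frac{(2n-1)(n-2)}{n(n-1)}|b|^2\,.
\end{multline*}
By~\eqref{E.Dirac2}, this quantity is equal to $\frac{n(n-1)}2+\frac{2(n-1)}n|b|^2+\cR$. As $\nabla u=\frac{n-1}n\,ub$, the formula follows. The signs of the three terms are given by Lemma~\ref{L.algebra}.
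\end{proof}

\subsection{Technical estimates}\label{SS.tech}

The first of the next two formulas is a weighted Schr\"odinger--Lichnerowicz formula. The second one is modeled on the integral formulas of Hermitian geometry that relate scalar curvatures to torsion (cf.~\cite{Gauduchon}).

\begin{lemma}\label{L.identities}
Under the hypotheses of Theorem~\ref{T.identity}, the function $u^2(|a|^2+|b|^2+|\Theta|^2)$ is integrable, $u\in H^1(\Sp^n)$, and
\begin{align}
\int Pu^2&=\int u^2\Big(\frac{n(n-1)}4+|a|^2+|\Theta|^2+\frac{n-2}n|b|^2\Big)\,,\label{E.I}\\
\int Pu^2&=\int u^2\Big(\frac12|\om|^2+2|a|^2+Q-\frac2n\,\om(a,b)\Big)\,.\label{E.II}
\end{align}
\end{lemma}

\begin{proof}
If $T_{ij}=-T_{ji}$ is a spinor-valued $2$-form of class $H^1$, then
\begin{equation}\label{E.weak}
\int\big\lan T_{ij},(\tfrac12\ga_{ij}-iF_{ij})\psi\big\ran=-2\int\lan\nabla_i^AT_{ij},\nabla_j^A\psi\ran\,.
\end{equation}
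Indeed, for arbitrary smooth $A$, $T$ and $\psi$ this follows from~\eqref{E.curv} by integrating by parts. By the Sobolev embedding, both sides are continuous when $T$ and $\psi$ converge in $H^1$, $A$ in $L^n$ and $dA$ in $L^{n/2}$, so the general case follows by mollification.

Let $k:=2-\frac2n$, so that $u^2=e^{kf}$. Fix a smooth nondecreasing function $\vartheta$ that vanishes on $(-\infty,-2]$ and equals~$1$ on $[-1,\infty)$. For $\ep>0$ put $w:=e^{kf}\vartheta(\ep f)$, and denote by $w'=kw+\ep e^{kf}\vartheta'(\ep f)$ its derivative with respect to~$f$. We shall apply~\eqref{E.weak} to
\[
T_{ij}=we^{-2f}\ga_{ij}\psi\qquad\text{and}\qquad T_{ij}=iwe^{-2f}\om_{ij}\psi\,.
\]
Since $k<2$, both are smooth functions of $\psi$ with bounded derivative, so they are of class~$H^1$.

For the first choice, the integrand on the left of~\eqref{E.weak} is $w\big(\frac{n(n-1)}2-2P\big)$. The equation $\ga_j\Xi_j=0$ gives $\ga_{ij}\Xi_j=-\Xi_i$. As $\ga_{ij}$ is skew-Hermitian, we find
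\[
\Real\lan\nabla_i^AT_{ij},\nabla_j^A\psi\ran=\Real\big\lan(w'-2w)b_i\chi+w\,\Xi_i,\Xi_i\big\ran=(w'-w)|b|^2+w\big(|a|^2+|\Theta|^2\big)\,.
\]
Hence
\begin{equation}\label{E.Iep}
\int wP=\int w\Big(\frac{n(n-1)}4+|a|^2+|\Theta|^2\Big)+\int(w'-w)|b|^2\,.
\end{equation}

For the second choice, the integrand on the left of~\eqref{E.weak} is $w(|\om|^2-2P)$. From $\nabla_j^A\chi=-ia_j\chi+\Theta_j$ and~\eqref{E.Dirac} we obtain the Gordon identity
\[
\nabla_j\om_{ij}=2\Imag\lan\chi,\ga_i\ga_j\Theta_j\ran=2a_i-2\om_{ij}b_j\,.
\]
Moreover, $\Imag\lan\chi,\Xi_j\ran=-a_j$ and $\om_{ij}\Imag\lan\Xi_i,\Xi_j\ran=Q+2\om(a,b)$. Therefore
\begin{align*}
\Real\lan\nabla_i^AT_{ij},\nabla_j^A\psi\ran&=-\big((w'-2w)b_i\om_{ij}+w\nabla_i\om_{ij}\big)a_j+w\big(Q+2\om(a,b)\big)\\
&=(w'-2w)\,\om(a,b)+w\big(2|a|^2+Q\big)\,,
\end{align*}
so that
\begin{equation}\label{E.IIep}
\int wP=\int w\Big(\frac12|\om|^2+2|a|^2+Q\Big)+\int(w'-2w)\,\om(a,b)\,.
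\end{equation}

We now let $\ep\to0$. The function $|F|_*u^2$ is integrable because $\psi\in L^{\frac{2n}{n-2}}$. Since $w'-w\geq(k-1)w$ and $k>1$, Equation~\eqref{E.Iep} and Fatou's lemma show that $u^2(|a|^2+|b|^2+|\Theta|^2)$ is integrable. The truncations $(u-t)_+$, $t>0$, are then bounded in $H^1$, so $u\in H^1$. Finally, dominated convergence turns \eqref{E.Iep} and~\eqref{E.IIep} into \eqref{E.I} and~\eqref{E.II}.
\end{proof}

The second lemma is purely algebraic. When $n\geq7$ not every unit spinor is of the form~\eqref{E.pure} in a suitable frame, and the point is that the estimate holds for all of them.

\begin{lemma}\label{L.algebra}
Let $\chi$ be a unit spinor and let $\Theta_1,\dots,\Theta_n$ be orthogonal to $\chi$. Then
\[
|\om|^2\leq\nu\,,\qquad Q\leq|\Theta|^2\,,\qquad|\ga_i\Theta_i|^2\leq(n-1)\big(2|\Theta|^2-Q\big)\,.
\]
If all three are equalities, then $|J|=1$, $\ga(J)\chi=\chi$ and $\Theta_i=z(\ga_i-J_i)\chi$ for some $z\in\CC$.
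\end{lemma}

\begin{proof}
Choose the frame so that $\om=\sum_j\la_j\,e^{2j-1}\wedge e^{2j}$ with $\la_j\geq0$. Then $\la_j=\lan\chi,s_j\chi\ran\leq1$, which gives the first inequality. For any $n$-tuple of spinors~$Y$, set $Y_j^\pm:=\frac1{\sqrt2}(Y_{2j-1}\mp iY_{2j})$. This is a unitary change of variables, and
\[
Q=\sum_j\la_j\big(|\Theta_j^+|^2-|\Theta_j^-|^2\big)\,.
\]
This proves the second inequality and shows that
\[
2|\Theta|^2-Q=2|\Theta_n|^2+\sum_j\Big((2-\la_j)|\Theta_j^+|^2+(2+\la_j)|\Theta_j^-|^2\Big)\,.
\]

For unit spinors we write $d(\chi,\zeta):=(1-|\lan\chi,\zeta\ran|^2)^{1/2}$. This is the norm of the difference of the corresponding projections, so it satisfies the triangle inequality. Given a unit spinor $\zeta$, let $Y_i:=\ga_i\zeta$ and $\sigma_j:=\lan\zeta,s_j\zeta\ran$, so that $|Y_j^\pm|^2=1\pm\sigma_j$. As $\Theta_n\perp\chi$, the Cauchy--Schwarz inequality yields
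\[
|\lan\zeta,\ga_i\Theta_i\ran|^2=|\lan Y_i,\Theta_i\ran|^2\leq K\,\big(2|\Theta|^2-Q\big)\,,
\]
where
\[
K:=\frac12d(\chi,\ga_n\zeta)^2+\sum_j\Big(\frac{1+\sigma_j}{2-\la_j}+\frac{1-\sigma_j}{2+\la_j}\Big)\,.
\]
We have to show that $K\leq n-1$.

Let $\alpha_j:=1-\la_j$ and $\beta_j:=\frac12(1-\sigma_j)$, which lie in $[0,1]$, and $y_j:=\alpha_j+\beta_j$. The bounds $\frac1{2-\la_j}\leq\frac{1+\la_j}2$ and $\frac1{2+\la_j}\leq\frac12$ give
\[
K\leq n-1+\frac12d(\chi,\ga_n\zeta)^2-\sum_j(y_j-\alpha_j\beta_j)\,.
\]
Since $y_j-\alpha_j\beta_j\geq y_j-\frac14y_j^2\geq\frac34\min\{y_j,1\}$, the last sum is at least $\frac34\min\{\sum_jy_j,1\}$. On the other hand, the projection onto $\chi_0^\perp$ is bounded above by $\sum_j\frac12(1-s_j)$, and $\ga_n$ commutes with each $s_j$. Therefore $d(\chi,\chi_0)^2\leq\frac12\sum_j\alpha_j$ and $d(\ga_n\zeta,\chi_0)^2\leq\sum_j\beta_j$, whence
\[
d(\chi,\ga_n\zeta)^2\leq\bigg[\Big(\frac12\sum_j\alpha_j\Big)^{\frac12}+\Big(\sum_j\beta_j\Big)^{\frac12}\bigg]^2\leq\frac32\sum_jy_j\,.
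\]
As $d\leq1$ too, we conclude that $K\leq n-1$.

Suppose now that the three inequalities are equalities. The first one gives $\la_j=1$ for all~$j$, so $\chi\in\CC\chi_0$ and~\eqref{E.pure} holds. The second one gives $\Theta_n=0$ and $\Theta_j^-=0$. If $\Theta\neq0$, take $\zeta$ parallel to $\ga_i\Theta_i$. Then
\[
(n-1)|\Theta|^2=\Big|\sum_j\lan Y_j^+,\Theta_j^+\ran\Big|^2\leq|\Theta|^2\sum_j(1+\sigma_j)\,.
\]
It follows that $\sigma_j=1$ for all $j$, so $\zeta\in\CC\chi$ and $Y_j^-=0$, and that $(\Theta_j^+)_j$ is proportional to $(Y_j^+)_j$. Hence $\Theta_i=z\ga_i\chi$ for $i<n$. In view of~\eqref{E.pure}, this is the claim.
\end{proof}

\section{A Sobolev inequality for balanced functions}\label{S.Sobolev}

In this section we prove Theorem~\ref{T.Sobolev}. The dimension $n\geq5$ may be even or odd, and we do not use the summation convention. We write
\[
p:=\frac{2n}{n-2}\leq\frac{10}3\,,\qquad c:=\frac{n(n-2)}4\,,\qquad\Lambda:=\frac{(n-1)^2}4=c+\frac14\,.
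\]
Then $\cE(u)=\cY(u)+\frac14\int u^2$, where $\cY(u):=\int(|\nabla u|^2+cu^2)$ is conformally invariant. The sharp Sobolev inequality on the sphere (see e.g.~\cite{Beckner}) states that
\begin{equation}\label{E.Sob}
\cY(u)\geq c\,\|u\|_{L^p}^2\qquad\text{for all }u\in H^1(\Sp^n)\,.
\end{equation}
The coordinate functions $x_1,\dots,x_{n+1}$ satisfy $\Delta x_i=-nx_i$ and $\nabla x_i\cdot\nabla x_j=\de_{ij}-x_ix_j$. We consider the minimization problem
\begin{equation}\label{E.mu}
\mu:=\inf\big\{\cE(u):u\text{ is balanced and }\|u\|_{L^p}=1\big\}\leq\Lambda\,.
\end{equation}

\subsection{The main argument}

The strategy is to evaluate the second variation at a minimizer along $n+1$ directions that are tangent to the constraints. Their sum consists of a negative multiple of $\int|\nabla u|^2$ and of two error terms, and we shall see that the errors are too small to compensate for it. The existence of a minimizer and a bound for its second moments are established in Section~\ref{SS.lemmas}.

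\begin{proof}[Proof of Theorem~\ref{T.Sobolev}]
By Lemma~\ref{L.exist} the infimum~\eqref{E.mu} is attained, so it suffices to prove that every minimizer $u$ is constant. Replacing $u$ by $|u|$, we can assume that $u\geq0$. The differentials of the $n+2$ constraints are linearly independent, so there is some $\beta\in\RR^{n+1}$ such that
\begin{equation}\label{E.EL}
-\Delta u+\Lambda u=(\mu+\beta\cdot x)\,u^{p-1}\,.
\end{equation}
By Trudinger's regularity theorem~\cite{Trudinger} and the maximum principle, $u$ is smooth and positive. The linearized operator
\[
\cL:=-\Delta+\Lambda-(p-1)(\mu+\beta\cdot x)u^{p-2}
\]
satisfies $\int\phi\,\cL\phi\geq0$ for every smooth $\phi$ such that
\begin{equation}\label{E.tangent}
\int u^{p-1}\phi=0\,,\qquad\int x\,u^{p-1}\phi=0\,.
\end{equation}

We rotate the coordinates so that the matrix $\int x_ix_ju^p$ is diagonal, and we set
\begin{gather*}
G:=\int|\nabla u|^2\,,\qquad m:=\int u^2\,,\qquad\theta_i:=\frac1m\int x_i^2u^2\,,\\
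N_i:=\int x_i^2u^p\,,\qquad T_i:=\int x_i^2(\beta\cdot x)u^p\,.
\end{gather*}
Then $\mu=G+\Lambda m$, $\sum\theta_i=\sum N_i=1$ and $\sum T_i=0$. By Lemma~\ref{L.moments}, $N_i\leq\frac14$.

Consider the infinitesimal conformal transformations
\[
Z_i:=\nabla x_i\cdot\nabla-\frac{n-2}2x_i\,.
\]
The covariance of the conformal Laplacian means that $(-\Delta+c)Z_i=(Z_i-2x_i)(-\Delta+c)$. Applying this to~\eqref{E.EL} we get
\begin{equation}\label{E.LZ}
\cL Z_iu=\tfrac12x_iu+(\beta_i-x_i\,\beta\cdot x)\,u^{p-1}\,.
\end{equation}
Integrating by parts, for any smooth function $h$ we also have
\begin{equation}\label{E.parts}
\int hu^{p-1}Z_iu=-\frac1p\int(\nabla x_i\cdot\nabla h)\,u^p\,,\qquad\int hu\,Z_iu=\int\Big(hx_i-\frac12\nabla x_i\cdot\nabla h\Big)u^2\,.
\end{equation}

Let us first estimate the multiplier $\beta$. We pair~\eqref{E.LZ} with $u$ and use~\eqref{E.parts} and the formula $\cL u=-(p-2)(\mu+\beta\cdot x)u^{p-1}$. This gives the Kazdan--Warner identity~\cite{KW}
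\[
(1-N_i)\beta_i=-\frac p4\int x_iu^2\,.
\]
The function $\frac2pu^p+\frac2n-u^2$ is nonnegative by Young's inequality, and its integral is $1-m$. Since $u$ is balanced, its first moment is $-\int xu^2$. Hence $|\int xu^2|\leq1-m$. By~\eqref{E.Sob} we have $1-m\leq G/c$, and therefore
\begin{equation}\label{E.beta}
|\beta|\leq\frac p3\,\frac Gc\,.
\end{equation}

Next we introduce the test functions
\[
\phi_i:=x_iu+\tau_iZ_iu\,,\qquad\tau_i:=\frac{pN_i}{1-N_i}\,,
\]
which satisfy~\eqref{E.tangent} by~\eqref{E.parts}. Using \eqref{E.EL}, \eqref{E.LZ}, \eqref{E.parts} and that $u$ is balanced, we compute
\begin{align*}
\int x_iu\,\cL(x_iu)&=m(1-\theta_i)-(p-2)(\mu N_i+T_i)\,,\\
\int x_iu\,\cL Z_iu&=\frac m2\theta_i-T_i\,,\\
\int Z_iu\,\cL Z_iu&=\frac m4(3\theta_i-1)-\frac2pT_i\,.
\end{align*}
Since $(p-2)\Lambda=n+\frac1{n-2}$, the inequality $\sum_i\int\phi_i\,\cL\phi_i\geq0$ becomes
\begin{equation}\label{E.second}
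\frac{4G}{n-2}\leq I_1+I_2\,,
\end{equation}
where
\[
I_1:=m\sum_i\Big(\tau_i\theta_i+\frac{\tau_i^2}4(3\theta_i-1)\Big)-\frac m{n-2}\,,\qquad I_2:=-\sum_i\frac{2pN_i}{(1-N_i)^2}\,T_i\,.
\]

We start with $I_2$. The coefficients $2pN_i(1-N_i)^{-2}$ lie in $[0,\frac{8p}9]$, and we can subtract $\frac{4p}9$ from all of them because $\sum T_i=0$. Moreover, $\int|\beta\cdot x|u^p\leq\frac12|\beta|$ because $N_i\leq\frac14$. Together with~\eqref{E.beta}, this gives
\begin{equation}\label{E.I2}
I_2\leq\frac{4p}9\int|\beta\cdot x|\,u^p\leq\frac{2p^2}{27}\,\frac Gc\leq\frac Gc=\frac{4G}{n(n-2)}\,.
\end{equation}

To estimate $I_1$ we write
\[
\theta_i=\frac1{n+1}+\de_i\,,\qquad\tau_i=\frac2{n-2}+\ep_i\,,\qquad\sigma:=\frac{n+1}{n-2}\leq2\,.
\]
As $0\leq\tau_i\leq\frac p3$, we have $|\ep_i|\leq\frac23$. The terms of $I_1$ that do not contain any $\ep_i$ cancel because $\sum\theta_i=1$, and we are left with
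\[
I_1=m\sum_iX_i\,,\qquad X_i:=\sigma\ep_i\de_i+\frac34\ep_i^2\de_i-\frac{\ep_i^2}{4\sigma}\,.
\]
Now
\[
X_i\leq\frac52|\ep_i||\de_i|-\frac{\ep_i^2}8\leq\min\Big\{\frac{25}2\de_i^2,\,\frac53|\de_i|\Big\}\,.
\]
Since $0<\theta_i\leq\frac16+|\de_i|$, it follows that $\theta_iX_i\leq(\frac{25}{12}+\frac53)\de_i^2=\frac{15}4\de_i^2$. Thus $I_1\leq\frac{15}4mS$ with $S:=\sum_i\de_i^2/\theta_i$.

It remains to bound $S$. The function $h:=\sum_i\frac{\de_i}{\theta_i}x_i^2$ satisfies
\[
-\Delta h=2(n+1)\sum_i\frac{\de_i}{\theta_i}\Big(x_i^2-\frac1{n+1}\Big)\,,\qquad|\nabla h|^2\leq4\sum_i\frac{\de_i^2}{\theta_i^2}x_i^2\,.
\]
Consequently,
\[
2(n+1)\,mS=-\int u^2\Delta h=2\int u\,\nabla u\cdot\nabla h\leq4\sqrt{G\,mS}\,.
\]
This shows that $mS\leq4G/(n+1)^2$, so
\begin{equation}\label{E.I1}
I_1\leq\frac{15\,G}{(n+1)^2}\,.
\end{equation}

Inserting \eqref{E.I2} and~\eqref{E.I1} in~\eqref{E.second} and multiplying by $n-2$, we arrive at
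\[
4G\leq\Big(\frac{15(n-2)}{(n+1)^2}+\frac4n\Big)G\leq\Big(\frac54+\frac45\Big)G\,.
\]
Hence $G=0$ and $u$ is constant.
\end{proof}

\subsection{Some technical lemmas}\label{SS.lemmas}

The first lemma says that a balanced function of low energy cannot put much mass near a pair of antipodal points.

\begin{lemma}\label{L.moments}
Let $u$ be balanced, with $\|u\|_{L^p}=1$ and $\cE(u)\leq\Lambda$. Then $\int(e\cdot x)^2|u|^p\leq\frac14$ for every unit vector $e$.
\end{lemma}

\begin{proof}
Let $N$ denote this integral. The Lipschitz functions $h_\pm:=(1\pm e\cdot x)^{1/2}$ satisfy $h_+^2+h_-^2=2$ and $|\nabla h_+|^2+|\nabla h_-|^2=\frac12$, so
\begin{equation}\label{E.IMS}
\cY(uh_+)+\cY(uh_-)=2\cE(u)\leq2\Lambda\,.
\end{equation}
Put $d:=\frac2{n-2}\leq\frac23$ and $r:=\frac p2=1+d$. By Taylor's formula, $t^{-2}((1+t)^r-1-rt)$ is decreasing on $[-1,1]$ because $1<r<2$. Hence $(1+t)^r\geq1+rt+(2^r-1-r)t^2$ on this interval. As $u$ is balanced, we infer that
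\[
\int|uh_\pm|^p\geq1+(2^r-1-r)N\,.
\]
We have $\Lambda/c=1+y$, where $y:=\frac1{n(n-2)}\leq\frac1{15}$ and $ry=\frac{d^2}4$. Then \eqref{E.Sob} and~\eqref{E.IMS} imply
\[
(2^r-1-r)N\leq(1+y)^r-1\leq ry\Big(1+\frac{dy}2\Big)\leq\frac{46}{45}\cdot\frac{d^2}4\,.
\]
On the other hand, using that $d\geq\frac32d^2$,
\[
2^r-1-r\geq(2\log2-1)\,d+(\log2)^2d^2\geq1.05\,d^2\,.
\]
Since $\frac{46}{45}<1.05$, the lemma follows.
\end{proof}

\begin{lemma}\label{L.exist}
The infimum~\eqref{E.mu} is attained.
\end{lemma}

\begin{proof}
If $\mu=\Lambda$, the constant function is a minimizer. Otherwise, take a minimizing sequence $u_k\geq0$ with $\cE(u_k)\leq\Lambda$. By Lions' concentration-compactness lemma~\cite{Lions}, along a subsequence we have $u_k\rightharpoonup u$ in $H^1$ and $u_k^p\rightharpoonup u^p+\sum_{j\geq1}t_j\de_{y_j}$ as measures, with distinct points $y_j$ and
\begin{equation}\label{E.Lions}
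\mu\geq\cE(u)+c\sum_{j\geq1}t_j^{2/p}\,.
\end{equation}
Let $t:=\sum_{j\geq1}t_j$ and $t_0:=\int u^p=1-t$. If $t=0$ then $u$ is a minimizer, so let us assume that $t>0$.

From \eqref{E.Lions} and~\eqref{E.Sob} we get
\[
1+\frac1{n(n-2)}\geq\sum_{j\geq0}t_j^{1-\frac2n}\geq\Big(\max_{j\geq0}t_j\Big)^{-\frac2n}\,,
\]
so $\max_{j\geq0}t_j\geq e^{-1/6}>\frac56$. Lemma~\ref{L.moments} shows that $t_j\leq\frac14$ for $j\geq1$. The maximum is therefore $t_0$, and $t<\frac16$.

We now balance $u$ at a cost that is linear in $t$. Passing to the limit in the constraint and in Lemma~\ref{L.moments}, we have $|\int xu^p|\leq t$ and $\int(e\cdot x)^2u^p\leq\frac14$ for all unit vectors $e$. By Lemma~\ref{L.Hersch} there is some $v=|v|e$ with $\int\Psi_v\,u^p=0$. In terms of $s:=\frac{2|v|}{1+|v|^2}$,
\[
e\cdot\Psi_v(x)=\frac{e\cdot x+s}{1+s\,e\cdot x}\geq e\cdot x+\frac s{1+s}\big(1-(e\cdot x)^2\big)\,.
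\]
Integrating against $u^p$ gives $\frac s{1+s}(\frac34-t)\leq t$, and hence
\[
|\Psi_v'|^2\leq\frac{1+s}{1-s}\leq1+\frac{2t}{\frac34-3t}\leq1+8t\,.
\]
Define $\tilde u$ by $u=|\Psi_v'|^{\frac{n-2}2}\,\tilde u\circ\Psi_v$. This function is balanced, and it satisfies $\int\tilde u^p=1-t$, $\cY(\tilde u)=\cY(u)$ and $\int\tilde u^2=\int|\Psi_v'|^2u^2$. Since $\int u^2\leq1$, we deduce from~\eqref{E.Lions} that
\[
\mu(1-t)\leq\mu(1-t)^{2/p}\leq\cE(\tilde u)\leq\cE(u)+2t\leq\mu-c\,t^{2/p}+2t\,.
\]
Thus $c\,t^{-2/n}\leq\mu+2\leq c+\frac94$. This is impossible, because $t<\frac16$ implies $c\,(t^{-2/n}-1)\geq\frac{n-2}2\log6>\frac94$.
\end{proof}

\section{Optimality of the Hopf magnetic fields}\label{S.main}

\subsection{The sharp inequality and its equality case}

By Proposition~\ref{P.transfer} in the Appendix, Theorem~\ref{T.main} follows from Proposition~\ref{P.Hopf}, the pointwise inequality~\eqref{E.norms} and the next result. The factor $|\Sp^n|^{2/n}$ is absent from it because we use the probability measure.

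\begin{theorem}\label{T.sphere}
Let $n\geq5$ be odd. If an admissible potential on $\Sp^n$ has a zero mode, then $\big\||F|_*\big\|_{L^{n/2}}\geq\frac{n(n-1)}2$. Equality holds if and only if $F$ is a Hopf magnetic field.
\end{theorem}

\begin{proof}
Let $\psi$ be a zero mode, $u:=|\psi|^{\frac{n-1}n}$ and $p:=\frac{2n}{n-2}$. For $\Phi=\Psi_v^{-1}$, Equation~\eqref{E.cov} shows that $u_\Phi:=|\psi_\Phi|^{\frac{n-1}n}$ satisfies $u_\Phi^p=|\Phi'|^{n+\frac1{n-2}}\,u^p\circ\Phi$. Changing variables,
\[
\int x\,u_\Phi^p=\int\Psi_v\,|\Psi_v'|^{-\frac1{n-2}}\,u^p\,,
\]
and this vanishes for some $v$ by Lemma~\ref{L.Hersch}. The statement is conformally invariant, so we can assume that $u$ is balanced. H\"older's inequality and Theorems~\ref{T.identity} and~\ref{T.Sobolev} then give
\[
\big\||F|_*\big\|_{L^{n/2}}\|u\|_{L^p}^2\geq\int Pu^2\geq\frac{2n}{n-1}\,\cE(u)\geq\frac{n(n-1)}2\,\|u\|_{L^p}^2\,,
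\]
which is the desired bound. It is attained by the Hopf magnetic fields in view of Proposition~\ref{P.Hopf}.

Conversely, suppose that equality holds. Then $u$ is constant, so we may take $\psi=\chi\in H^1$ and $b=0$. Moreover $\cR=0$ almost everywhere. By Lemma~\ref{L.algebra}, $|J|=1$, $\ga(J)\chi=\chi$ and $\Theta_i=z(\ga_i-J_i)\chi$ for some function~$z$. Equation~\eqref{E.Dirac} becomes $(n-1)z\chi=i\ga(a)\chi$. Since $\ga(a)$ is Hermitian, $z=\frac i2h$ with $h$ real, and
\[
a_i=\Real\lan\ga_i\chi,\ga(a)\chi\ran=\frac{n-1}2\,hJ_i\,.
\]
Substituting in~\eqref{E.Xi}, we find
\begin{equation}\label{E.Killing}
\nabla_i^A\chi=\frac{ih}2\ga_i\chi-\frac{inh}2J_i\chi\,,\qquad\nabla_iJ_j=2\Real\lan\ga_j\chi,\nabla_i^A\chi\ran=h\,\om_{ij}\,.
\end{equation}
Thus $J$ is a weak solution of the Killing equation, and hence a smooth Killing field. It has unit length, so $J^\flat$ is a Hopf form and $\sum_{i,j}(\nabla_iJ_j)^2=n-1$. It follows that $h^2=1$. As $h=\frac1{n-1}\om_{ij}\nabla_iJ_j$ belongs to $H^1$, it is constant.

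Therefore $\eta:=hJ^\flat$ is a Hopf form too. With $A':=A-\frac n2\eta$, the first equation in~\eqref{E.Killing} reads $\nabla_i^{A'}\chi=\frac{ih}2\ga_i\chi$. In the trivialization by Killing spinors with constant $\frac{ih}2$, this says that $d\chi=iA'\chi$. Taking the exterior derivative we get $dA'=0$, that is, $F=\frac n2d\eta$.
\end{proof}

\subsection{Optimal metrics}

As in~\cite{EGP}, a minimizer of the conformally invariant norm that has constant length yields an optimal metric for the norms that are not conformally invariant. In the next statement, norms are computed with the Riemannian measure of~$g$.

\begin{corollary}\label{C.metrics}
Let $n\geq5$ be odd, $\frac n2<s\leq\infty$, and let $g$ be a smooth metric on $\Sp^n$ that is conformal to $\gcan$ and has the same volume. If an admissible potential has a zero mode on $(\Sp^n,g)$, then
\[
\|F\|_{L^s_g}\geq n\sqrt\nu\,|\Sp^n|^{\frac1s}\,.
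\]
Equality holds if and only if $g=\Phi^*\gcan$ and $F=\frac n2\Phi^*d\eta$ for a conformal diffeomorphism $\Phi$ and a Hopf form $\eta$.
\end{corollary}

\begin{proof}
By conformal invariance, \eqref{E.norms} and Theorem~\ref{T.sphere}, we have $\|F\|_{L_g^{n/2}}\geq n\sqrt\nu\,|\Sp^n|^{2/n}$, so the bound follows from H\"older's inequality. Equality holds precisely when $F=\frac n2\Phi^*d\eta$ and $|F|_g$ is constant. Such a field also has constant length for the metric $\Phi^*\gcan$. The latter condition thus means that $g$ is a constant multiple of $\Phi^*\gcan$, and the constant is $1$ because the volumes agree.
\end{proof}

\appendix

\section{From Euclidean space to the sphere}\label{S.app}

Here we check that the rough zero modes of Theorem~\ref{T.main} fit in the framework of Section~\ref{S.identity}. The integrability of zero modes was established in~\cite{FL1}, and we include a short argument for the reader's convenience.

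\begin{proposition}\label{P.transfer}
Suppose that $A\in L^n(\RR^n)$ has a zero mode and that $dA\in L^{n/2}(\RR^n)$. Then the pullback of $A$ to $\Sp^n$ by the stereographic projection is admissible and has a zero mode in $H^1(\Sp^n)$. Conversely, a smooth zero mode on $\Sp^n$ gives a zero mode on $\RR^n$.
\end{proposition}

\begin{proof}
For $1<s<n$ let $s^*:=\frac{ns}{n-s}$. The free Dirac operator $D_0$ has an inverse that is bounded from $L^s$ to $L^{s^*}$, both on $\RR^n$ (by the Hardy--Littlewood--Sobolev inequality) and on $\Sp^n$. On either space, a solution $\psi\in L^r$ of $D_A\psi=0$ with $\frac n{n-1}<r<\infty$ satisfies $\psi=D_0^{-1}\ga(A)\psi$, because there are no nontrivial harmonic spinors in $L^r$.

Fix $s\in(1,n)$ with $s\leq r$. We split $A=A_1+A_2$, where $A_2$ is bounded and compactly supported and $\|A_1\|_{L^n}$ is so small that $D_0^{-1}\ga(A_1)$ is a contraction on $L^r$ and on $L^{s^*}$. Since $D_0^{-1}\ga(A_2)\psi\in L^r\cap L^{s^*}$, a Neumann series shows that $\psi\in L^{s^*}$. Iterating, we obtain that $\psi\in L^t$ for all $t\in(\frac n{n-1},\infty)$.

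In particular, a zero mode on $\RR^n$ belongs to $L^{\frac{2n}{n-1}}$. This norm is conformally invariant, as are $\|A\|_{L^n}$ and $\|F\|_{L^{n/2}}$. We thus obtain $\psi$, $A$ and $F$ on $\Sp^n$ in the same Lebesgue spaces, and they satisfy $D_A\psi=0$ and $dA=F$ away from one point. Both equations extend across this point, because there are cutoff functions around it whose gradients tend to zero in $L^s$ for every $s<n$. The previous paragraph, applied on the sphere, gives $\psi\in L^{\frac{2n}{n-2}}$. Then $D_0\psi=\ga(A)\psi\in L^2$, so $\psi\in H^1(\Sp^n)$.

For the converse, note that a bounded spinor on $\Sp^n$ corresponds to a spinor on $\RR^n$ that is $O((1+|x|)^{1-n})$, and this is square integrable.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aubin}
T. Aubin, Meilleures constantes dans le th\'eor\`eme d'inclusion de Sobolev et un th\'eor\`eme de Fredholm non lin\'eaire pour la transformation conforme de la courbure scalaire, J. Funct. Anal. 32 (1979) 148--174.

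\bibitem{Beckner}
W. Beckner, Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality, Ann. of Math. 138 (1993) 213--242.

\bibitem{BM}
B. Bieganowski, J. Mederski, Explicit counterexamples to Frank--Loss optimizer conjectures for critical Dirac and vector Sobolev inequalities, arXiv:2610.15787.

\bibitem{CY}
S.-Y.A. Chang, P.C. Yang, A perturbation result in prescribing scalar curvature on $S^n$, Duke Math. J. 64 (1991) 27--69.

\bibitem{DM}
G.V. Dunne, H. Min, Abelian zero modes in odd dimensions, Phys. Rev. D 78 (2008) 067701.

\bibitem{EGP}
A. Enciso, W. Gerner, D. Peralta-Salas, Optimal metrics for the first curl eigenvalue on $3$-manifolds, arXiv preprint, 2023.

\bibitem{FLieb}
R.L. Frank, E.H. Lieb, A new, rearrangement-free proof of the sharp Hardy--Littlewood--Sobolev inequality, in: Spectral theory, function spaces and inequalities, Birkh\"auser, Basel, 2012, 55--67.

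\bibitem{FL1}
R.L. Frank, M. Loss, Which magnetic fields support a zero mode?, J. Reine Angew. Math. 788 (2022) 1--36.

\bibitem{FL2}
R.L. Frank, M. Loss, A sharp criterion for zero modes of the Dirac equation, arXiv:2201.03610.

\bibitem{FLL}
J. Fr\"ohlich, E.H. Lieb, M. Loss, Stability of Coulomb systems with magnetic fields I. The one-electron atom, Comm. Math. Phys. 104 (1986) 251--270.

\bibitem{Gauduchon}
P. Gauduchon, La $1$-forme de torsion d'une vari\'et\'e hermitienne compacte, Math. Ann. 267 (1984) 495--518.

\bibitem{Ginoux}
N. Ginoux, The Dirac spectrum, Lecture Notes in Math. 1976, Springer, Berlin, 2009.

\bibitem{Hersch}
J. Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes, C. R. Acad. Sci. Paris S\'er. A 270 (1970) 1645--1648.

\bibitem{KW}
J.L. Kazdan, F.W. Warner, Scalar curvature and conformal deformation of Riemannian structure, J. Differential Geom. 10 (1975) 113--134.

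\bibitem{Lions}
P.-L. Lions, The concentration-compactness principle in the calculus of variations. The limit case, part 1, Rev. Mat. Iberoamericana 1 (1985) 145--201.

\bibitem{LY}
M. Loss, H.-T. Yau, Stability of Coulomb systems with magnetic fields III. Zero energy bound states of the Pauli operator, Comm. Math. Phys. 104 (1986) 283--290.

\bibitem{Trudinger}
N.S. Trudinger, Remarks concerning the conformal deformation of Riemannian structures on compact manifolds, Ann. Scuola Norm. Sup. Pisa 22 (1968) 265--274.

\bibitem{WZ1}
G. Wang, M. Zhang, On the sharp constants in curl-Sobolev inequalities on $\mathbb S^n$, arXiv:2607.19091.

\bibitem{WZ2}
G. Wang, M. Zhang, The sharp curl-Sobolev inequality, arXiv:2607.23827.

\end{thebibliography}

\end{document}
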